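\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Normal}{\mathcal{N}}
\newcommand{\Maj}{\mathcal{M}}
\newcommand{\Bg}{\mathsf{B}}
\newcommand{\Dt}{\mathsf{D}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\val}{val}
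\begin{document}

\begin{center}
{\bf\Large The Price of Imprecision for an Arbitrary Convex Null}

\vspace{.15in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A theory that is subject to systematic error predicts a set of distributions rather than a single one. The resulting loss of power is understood when this set is a ball in one of a few coordinatewise norms. We characterize it in the Gaussian sequence model for every compact convex uncertainty set, every noise covariance, and every norm of cotype 2. Such norms include all subspaces of $L_1$, the nuclear norm and, with a logarithmic loss, all Wasserstein-1 distances on finite spaces. Up to polylogarithmic factors and the diameter of the set, the critical separation is the sum of the simple-null rate and the size of the least favorable posterior covariance under the null. For the $\ell_1$ norm, the second term is the sum of the posterior standard deviations. A sample-splitting $\chi^2$-test with learned center and weights always attains this rate. The lower bound needs no product structure or symmetry: we show that any convex null can imitate extra Gaussian noise that is nearly as large as its own estimation error. The characterization extends to binned Poisson counts.
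\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The predictions of a scientific theory are seldom known exactly. In a collider experiment, the expected counts depend on calibrations, truncated calculations and simulators, and the analyst can only name a set that contains them. A claim of discovery must then rule out the whole set. The shape of that set is dictated by the experiment, and need not be related to the distance in which one measures a departure from the theory.

In the Gaussian sequence model $X\sim\Normal(v,\sigma^2I_d)$, this leads to the hypotheses
\begin{equation}\label{eq:problem}
H_0: v\in K\quad\text{versus}\quad H_1:\dist(v,K):=\inf_{w\in K}\norm{v-w}\ge\epsilon,
\end{equation}
where $K\subset\R^d$ is a compact convex \emph{uncertainty set} and $\norm{\cdot}$ is a norm. When $K$ is the ball of radius $\epsilon_0$ in the same norm, \eqref{eq:problem} is the \emph{tolerant testing} problem. \citet{kania} solved that case for the $\ell_1$ norm, building on \citet{ingster} and \citet{canonne}. For $\epsilon_0\lesssim\sigma d$, the smallest detectable $\epsilon$ is $\sigma d^{3/4}+\sqrt{\epsilon_0\sigma d}$ up to logarithms. The first term is the rate for a simple null. The second defines an \emph{interpolation regime}, in which an imprecision of size $\epsilon_0$ masks signals that are polynomially larger than $\epsilon_0$.

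Their work raises two general questions. First, which feature of an uncertainty set determines how much it can mask? They formulate the problem for a general set in their Section 6, but the available lower bounds treat one coordinate at a time, and even for $\ell_p$ balls with $1<p<2$ they leave the interpolation rate as a conjecture. Second, in their closing section they ask about the reach of a generic strategy: fit the null on half of the data, and test the fit on the other half.

We answer the first question for all convex $K$ and all norms of cotype 2, in the range where the masked signals are larger than $K$ itself. The answer is the minimax risk of an estimation problem posed entirely within the null. It follows that the generic strategy is optimal throughout this range, provided that the first half of the data also chooses the weights of the test statistic.

\paragraph*{Outline} Section~\ref{sec:overview} describes the results, and Section~\ref{sec:framework} defines the quantities that they involve. Section~\ref{sec:gaussian} contains the main theorem, the steps of its proof, and explicit rates. Section~\ref{sec:poisson} treats Poisson counts. The longer proofs are in the supplementary material.

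\paragraph*{Notation} The Euclidean norm of a vector or tensor is $|\cdot|$, and for matrices we also write it as $\norm{\cdot}_F$. Distances and diameters are taken in $\norm{\cdot}$. The letters $Z,Z',Z_1,\dots$ denote standard Gaussian vectors, independent of each other and of all previously defined variables. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends at most on the error levels $\alpha,\beta$, and $a\asymp b$ if also $b\lesssim a$. The constants $c,C$ follow the same convention. Total variation, relative entropy and mutual information are $\TV$, $\KL$ and $I(\cdot\,;\cdot)$.

\subsection{Overview of main results}\label{sec:overview}

Let $\epsilon^*(K)$ be the smallest $\epsilon$ at which \eqref{eq:problem} can be tested. The result is easiest to read for the $\ell_1$ norm.

\begin{theorem}[Informal version of Theorem~\ref{thm:main} for the $\ell_1$ norm]\label{thm:informal}
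For every compact convex $K\subset\R^d$, up to polylogarithmic factors in $d$,
\[
\epsilon^*(K)+\diam(K)\ \asymp\ \diam(K)+\sigma d^{3/4}+\sup_{\pi}\Bigg[E\bigg(\sum_{i=1}^d\sd(v_i\mid X)\bigg)^2\Bigg]^{1/2}.
\]
The supremum is over priors $v\sim\pi$ on $K$, and $\sd(v_i\mid X)$ is the posterior standard deviation.
\end{theorem}

Thus the price of imprecision is the sum of the error bars left after fitting the null. This explains the interpolation regime. Suppose each coordinate is $\pm\sigma$ with a small probability $q$, and zero otherwise. It contributes $q\sigma$ to the expected norm of $v$, but its error bar is of order $\sqrt q\,\sigma$. Setting $\epsilon_0=q\sigma d$ gives $\sqrt{\epsilon_0\sigma d}$.

For a general norm of cotype 2, the sum of error bars is replaced by the expected norm of a Gaussian vector whose covariance is the posterior covariance. We deduce that the square-root law above is the worst possible behavior for all such norms and all $K$ (Corollary~\ref{cor:sqrt}). We also compute the tolerant testing rates for the mixed norms $\ell_p(\ell_2)$ with $1\le p\le2$ (Corollary~\ref{cor:mixed}). These include the rate conjectured by \citet{kania} for $1<p<2$.

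The main work is the lower bound, which must turn hardness of \emph{estimation inside} $K$ into hardness of \emph{testing against the outside} of $K$. It has two steps.
\begin{enumerate}
\item[(i)] \emph{Regularization} (Theorem~\ref{thm:regular}). From any prior with a large posterior covariance, we extract a prior with a comparably large covariance under which $X$ satisfies a dimension-free Poincar\'e inequality.
\item[(ii)] \emph{Gaussian imitation} (Theorem~\ref{thm:imitate}). Under such a prior, a suitable weighted average of $O(\log d)$ independent draws cannot be distinguished from another weighted average plus an independent Gaussian vector. Convexity keeps both averages in $K$, while the Gaussian vector can be much longer than $\diam(K)$.
\end{enumerate}

\subsection{Related Work}

The closest results are the tolerant testing rates of \citet{ingster}, \citet{canonne} and \citet{kania}. Their lower bounds use products of univariate priors with matching moments, as in the estimation of non-smooth functionals \citep{lepski,cailow,wuyang}. A general convex set need not support a useful product prior. For Euclidean separation, \citet{blanchard} bound the range of rates over all convex nulls and analyze particular sets, and \citet{juditsky} study shape constraints in $L_p$. We know of no earlier formula that applies to each convex set. Our test follows the learn-then-test design of \citet{acharya}; see also \citet{robins}. What is new about it is the choice of weights for a general norm, and the proof that no other test does substantially better.

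Step (i) belongs to a line of work on decomposing a measure into well-behaved pieces. \citet{austin} obtains concentrated pieces at a controlled cost in entropy, and \citet{eldan} and \citet{elalaoui} obtain pieces of small average covariance by conditioning on a Gaussian observation. We need both a functional inequality on each piece and a decomposition that is essentially generated by a Gaussian observation. Our potential function comes from the convex-envelope description of strong data processing inequalities \citep{ahlswede,anantharam}. For the relation between these and Poincar\'e inequalities in Gaussian channels, see \citet{klartag} and \citet{lizadik}.

Step (ii) uses a cumulant expansion in the style of \citet{barbour}. The idea of bounding its remainder by iterating a Poincar\'e inequality is that of the higher-order Stein kernels of \citet{fathi}. Our weights solve a real-variable problem of Prouhet--Tarry--Escott type. Finally, the passage to Poisson counts uses the signed-kernel method of \citet{lou}; see \citet{teh} for a related comparison of the two channels.

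\section{The minimax framework for imprecise hypotheses}\label{sec:framework}

Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. A possibly randomized test for \eqref{eq:problem} is \emph{valid} if it rejects with probability at most $\alpha$ at every point of $H_0$. It is \emph{powerful} if it accepts with probability at most $\beta$ at every point of $H_1$. The \emph{critical separation} $\epsilon^*(K)$ is the infimum of the $\epsilon>0$ for which a valid and powerful test exists. For the ball $K=\{\norm{v}\le\epsilon_0\}$, we write $\epsilon_1^*(\epsilon_0)=\epsilon_0+\epsilon^*(K)$ for the smallest detectable norm.

\paragraph*{Cotype} The Gaussian cotype 2 constant $C_2$ of the norm is the least number such that
\[
\sum_i\norm{x_i}^2\le C_2^2\,E\Big\lVert\sum_ig_ix_i\Big\rVert^2
\]
for all finite families $(x_i)$, where the $g_i$ are independent $\Normal(0,1)$. The type 2 constant $T_2$ is the least number with $E\norm{\sum_ig_ix_i}^2\le T_2^2\sum_i\norm{x_i}^2$. The following examples are standard \citep{tomczak}.
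\begin{itemize}
\item Subspaces of $L_p$, $1\le p\le2$, have $C_2\le\sqrt{\pi/2}$. This covers all norms $\norm{Av}_p$, and the mixed norms $\ell_p(\ell_2)$.
\item The Schatten $p$-norms, $1\le p\le2$, have $C_2\le C$.
\item If the unit ball is a polytope with $N$ vertices, then $C_2\le C\sqrt{\log N}$. Indeed, $C_2$ is at most the type 2 constant of the dual norm, which embeds in $\ell_\infty^N$. This covers the Wasserstein-1 norm on any metric space with $d+1$ points, for which $N\le d(d+1)$.
\end{itemize}

\paragraph*{The size of a covariance matrix} Let
\[
\Maj=\{M\succeq0:\ \norm{x}^2\le x^\top Mx\text{ for all }x\in\R^d\}
\]
be the set of quadratic majorants of the norm. For $\Sigma\succeq0$, define
\[
\Gamma(\Sigma)=\inf_{M\in\Maj}\sqrt{\tr(M\Sigma)},\qquad
\gamma(\Sigma)=\big(E\norm{\Sigma^{1/2}Z}^2\big)^{1/2},\qquad \kappa=\max_{|x|=1}\norm{x}.
\]
The number $\Gamma(\Sigma)$ is the 2-summing norm of $\Sigma^{1/2}$, and the next lemma is classical in that language. Appendix~\ref{app:basic} proves it together with Lemma~\ref{lem:B}.

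\begin{lemma}\label{lem:Gamma}
\begin{enumerate}
\item[(a)] For $M_1,M_2\in\Maj$ and $0<t<1$, some $M\in\Maj$ satisfies both $M\preceq M_1/t$ and $M\preceq M_2/(1-t)$.
\item[(b)] $\Gamma$ is monotone, subadditive and continuous, $\Gamma^2$ is concave, and $\Gamma(\Sigma)^2\le\kappa^2\tr\Sigma$.
\item[(c)] $\gamma(\Sigma)\le\Gamma(\Sigma)\le C_2\,\gamma(\Sigma)$.
\item[(d)] $\inf_{M\in\Maj}\norm{M}_F^{1/2}=\max\{\Gamma(S):S\succeq0,\ \norm{S}_F\le1\}\ge\kappa$.
\end{enumerate}
\end{lemma}

For the $\ell_1$ norm, part (c) gives $\Gamma(\Sigma)\asymp\sum_i\sqrt{\Sigma_{ii}}$. We now define the \emph{detection term} and the \emph{background term}:
\begin{equation}\label{eq:DB}
\Dt=\sigma\inf_{M\in\Maj}\norm{M}_F^{1/2},\qquad
\Bg=\Bg(K,\sigma)=\sup_\pi\Big[E\,\Gamma\big(\Cov(v\mid v+\sigma Z)\big)^2\Big]^{1/2},
\end{equation}
where the supremum is over priors $v\sim\pi$ on $K$. We call $W$ a \emph{garbling} of $W'$ if $v\to W'\to W$ is a Markov chain.

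\begin{lemma}\label{lem:B}
\begin{enumerate}
\item[(a)] If $W$ is a garbling of $W'$, then $E\,\Gamma(\Cov(v\mid W'))^2\le E\,\Gamma(\Cov(v\mid W))^2$.
\item[(b)] $\Bg(K,\sigma)\le\Bg(K,t\sigma)\le t\,\Bg(K,\sigma)$ for $t\ge1$.
\item[(c)] The supremum in \eqref{eq:DB} may be restricted to finitely supported priors.
\end{enumerate}
\end{lemma}

\section{The Gaussian sequence model}\label{sec:gaussian}

\begin{theorem}\label{thm:main}
There is $c>0$, depending only on $\alpha$ and $\beta$, such that for every $d\ge1$, every $\sigma>0$, every norm on $\R^d$ and every nonempty compact convex $K\subset\R^d$,
\begin{equation}\label{eq:main}
\frac{c}{C_2}\bigg(\Dt+\frac{\Bg}{\log^{9/2}(ed)}\bigg)-\diam(K)\ \le\ \epsilon^*(K)\ \le\ \frac{18}{\sqrt{\alpha\beta}}\,(\Dt+\Bg).
\end{equation}
In particular, for every tolerance $\epsilon_0\ge0$, the radius $\epsilon_1^*(\epsilon_0)$ equals $\epsilon_0+\Dt+\Bg$ up to a factor $O(C_2\log^{9/2}(ed))$.
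\end{theorem}

A linear change of variables preserves convexity and $C_2$. The theorem therefore covers $X\sim\Normal(v,S)$ for any $S\succ0$. In that model $\Dt=\inf_{M\in\Maj}\norm{S^{1/2}MS^{1/2}}_F^{1/2}$, and $\Bg$ is computed from the posterior given $X$.

Some dependence on the norm and on the size of $K$ is necessary in the lower bound. For the $\ell_\infty$ norm, $\Dt\ge\sigma d^{1/4}$, whereas $\epsilon^*(\{0\})\lesssim\sigma\sqrt{\log(ed)}$. For the Euclidean norm, $\Dt=\sigma d^{1/4}$, whereas very large balls have $\epsilon^*(K)\lesssim\sigma$ \citep[Section 3.3]{kania}.

\subsection{Upper bound via sample splitting}

Split the observation into $X'=X+\sigma Z$ and $X''=X-\sigma Z$, which are independent $\Normal(v,2\sigma^2I_d)$ vectors. A \emph{learning rule} uses $X'$, and possibly independent randomness, to choose a center $\hat v\in K$ and weights $\hat M\in\Maj$. Given a rule and a threshold $t$, consider the test
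\begin{equation}\label{eq:test}
\text{reject if }\max(T,U)>t,\qquad
\begin{aligned}
T&=(X''-\hat v)^\top\hat M(X''-\hat v)-2\sigma^2\tr\hat M,\\
U&=2\sigma^2\norm{\hat M}_F.
\end{aligned}
\end{equation}
Under the alternative, the conditional mean of $T$ is at least $\epsilon^2$, whatever the rule does. The rule therefore only has to perform well under the null.

\begin{proposition}\label{prop:upper}
For some learning rule and threshold, the test \eqref{eq:test} is valid, and it is powerful whenever $\epsilon\ge18(\Dt+\Bg)/\sqrt{\alpha\beta}$.
\end{proposition}

The proof is in Appendix~\ref{app:upper}. It holds for every norm and loses no logarithm.

\subsection{Lower bounds via hidden Gaussian noise}

Put $\delta=(1-\alpha-\beta)/3$. Both terms of the lower bound come from the following form of Le Cam's method.

\begin{lemma}\label{lem:hidden}
Let $v_0,v_1$ be random vectors in $K$, and let $G\sim\Normal(0,\Sigma)$ be independent of them. If $\TV(v_0+\sigma Z,\ v_1+G+\sigma Z)\le\delta$, then $\epsilon^*(K)+\diam(K)\ge c\,\gamma(\Sigma)$.
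\end{lemma}

\begin{proof}
We may assume $\Sigma\ne0$. The Gaussian small-ball inequality states that $\Pr(\norm{G}\le t\gamma(\Sigma))\le Ct$ for all $t>0$ and a universal $C$; it follows from \citet{latala}. Hence, for a suitable $c$, we have $\dist(v_1+G,K)\ge c\gamma(\Sigma)-\diam(K)$ with probability at least $1-\delta$. Suppose a test is valid and powerful at some $\epsilon\le c\gamma(\Sigma)-\diam(K)$. Its rejection probabilities under the two mixtures differ by at least $(1-\delta)(1-\beta)-\alpha\ge2\delta$, a contradiction.
\end{proof}

\subsubsection{Lower bound for the detection term}

Let $S$ attain the maximum in Lemma~\ref{lem:Gamma}(d). Take $v_0=v_1$ to be a fixed point of $K$, and $\Sigma=\delta\sigma^2S$. Since $\KL(\Normal(0,I_d+\delta S)\,\|\,\Normal(0,I_d))\le\delta^2/4$, Pinsker's inequality shows that Lemma~\ref{lem:hidden} applies. With Lemma~\ref{lem:Gamma}(c), it gives
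\begin{equation}\label{eq:lowerD}
\epsilon^*(K)+\diam(K)\gtrsim\Dt/C_2 .
\end{equation}

\subsubsection{Lower bound for the background term}

The Gaussian vector just used is invisible on its own. We now hide one that may be easy to detect under a simple null. A random vector $Y$ has \emph{Poincar\'e constant} at most $\rho$ if $\Var f(Y)\le\rho E|\nabla f(Y)|^2$ for all smooth $f$ such that $f$ and $\nabla f$ grow at most polynomially. We call a prior $\nu$ \emph{$\rho$-regular} if, for $v\sim\nu$, the observation $v+\sigma Z$ has Poincar\'e constant at most $\rho\sigma^2$. The prior itself may be discrete.

\begin{theorem}[Gaussian imitation]\label{thm:imitate}
Let $\nu$ be a $\rho$-regular prior on $K$, and let $n\ge64\rho$ be an integer. There are random vectors $v_0,v_1$ in $K$ such that, for an independent $G\sim\Normal(0,\Cov\nu)$,
\[
\TV\Big(v_0+\sigma Z,\ \ v_1+\frac{G}{10n^3}+\sigma Z\Big)\le\sqrt d\;2^{-n}.
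\]
\end{theorem}

The proof is in Appendix~\ref{app:imitate}. If $\xi_1,\dots,\xi_n$ are independent centered draws from $\nu$, the $k$-th cumulant of $\sum_jt_j\xi_j$ is $\sum_jt_j^k$ times that of $\xi_1$. We move the weights so that $\sum_jt_j^2$ decreases while the next $n-1$ power sums stay fixed, and we replace the lost variance by Gaussian noise. Regularity ensures that the remaining cumulants are not visible.

Taking $n\asymp\rho+\log(ed)$ and applying Lemma~\ref{lem:hidden}, we get, for every norm and every $\rho$-regular prior $\nu$ on $K$,
\begin{equation}\label{eq:lowerreg}
\epsilon^*(K)+\diam(K)\gtrsim\frac{\gamma(\Cov\nu)}{(\rho+\log(ed))^3}.
\end{equation}
A least favorable prior in \eqref{eq:DB} need not be regular, and neither need its posteriors. The next result shows that regular priors nevertheless capture the background term.

\begin{theorem}[Regularization]\label{thm:regular}
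Let $\Gamma_*$ be the supremum of $\Gamma(\Cov\nu)$ over all $2$-regular priors $\nu$ on $K$. For a universal constant $C$,
\[
\Bg(K,\sigma)\le C\log^{3/2}(ed)\,(\Gamma_*+\kappa\sigma).
\]
\end{theorem}

The proof is in Appendix~\ref{app:regular}. A prior can fail to be regular only if it has a latent label about which the data are too informative. Conditioning on the worst such label restores regularity, but might destroy the covariance that we want to keep. We condition instead on a posterior sample of that label, drawn using a more precise observation. This reveals no more than the observation does, and we prove that it halves a measure of irregularity. Logarithmically many rounds suffice.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Proposition~\ref{prop:upper}. Write $\mathcal E=\epsilon^*(K)+\diam(K)$. By Lemma~\ref{lem:Gamma}(d) and \eqref{eq:lowerD}, $\kappa\sigma\le\Dt\lesssim C_2\mathcal E$. By \eqref{eq:lowerreg} and Lemma~\ref{lem:Gamma}(c), $\Gamma_*\lesssim C_2\log^3(ed)\,\mathcal E$. Theorem~\ref{thm:regular} then gives $\Bg\lesssim C_2\log^{9/2}(ed)\,\mathcal E$, which proves \eqref{eq:main}. For a ball, $\epsilon_1^*(\epsilon_0)\le\mathcal E\le2\epsilon_1^*(\epsilon_0)$, which proves the last claim.
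\end{proof}

\subsection{Consequences for tolerant testing}

The first consequence limits how much any uncertainty set can mask. Both corollaries are proved in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor:sqrt}
Let $w=\sigma\gamma(I_d)$ be the root mean squared error of $X$ as an estimator of $v$. For every norm and every compact convex $K$,
\[
\epsilon^*(K)\lesssim\Dt+C_2\sqrt{\log(ed)\cdot\diam(K)\cdot w}.
\]
If $K$ is the unit ball of a norm with type 2 constant $T_2$, then also $\epsilon^*(K)\lesssim\Dt+C_2T_2\diam(K)$.
\end{corollary}

For the $\ell_1$ norm, $w\asymp\sigma d$, so the first bound is attained up to logarithms by $\ell_1$ balls. By the second bound, an interpolation regime requires an uncertainty set with a large type 2 constant. Ellipsoids have $T_2=1$ and boxes have $T_2\le C\sqrt{\log(ed)}$, so neither produces one.

Next, let $d=gm$, split $v$ into blocks $v_1,\dots,v_g\in\R^m$, and let $\norm{v}=(\sum_j|v_j|^p)^{1/p}$.

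\begin{corollary}\label{cor:mixed}
Let $1\le p\le2$ and $\lambda=\epsilon_0/(\sigma m^{1/4})$. Up to polylogarithmic factors in $d$,
\[
\epsilon_1^*(\epsilon_0)\asymp\sigma m^{1/4}\cdot
\left\{\begin{array}{lll}
g^{1/p-1/4},&\text{if }0\le\lambda\le g^{1/(2p)},&\text{(Free tolerance regime)}\\[1ex]
g^{1/p-1/2}\,\lambda^{p/2},&\text{if }g^{1/(2p)}\le\lambda\le g^{1/p}.&\text{(Interpolation regime)}
\end{array}\right.
\]
The same holds for $\epsilon_1^*(\epsilon_0)-\epsilon_0$ when $(\lambda/g^{1/p})^{1-p/2}\le c/\log^3(ed)$.
\end{corollary}

For $m=1$ and $1<p<2$, this confirms the interpolation rate conjectured by \citet[Section 3.4]{kania}, by a route that bypasses their conjectured moment-matching inequality. For the group lasso norm $p=1$, the interpolation rate is smaller than $\sqrt{\epsilon_0w}$ by a factor $m^{1/8}$. The square-root law is therefore not always sharp.

\section{Systematic uncertainties in counting experiments}\label{sec:poisson}

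Suppose that we observe independent counts $N_i\sim\Poi(v_i)$, $1\le i\le d$, with $v\in[0,\infty)^d$. Let $\epsilon^*_{\Poi}(K)$ be the critical separation for \eqref{eq:problem} in this model. We assume that each background rate is known within a factor of two and that no bin is nearly empty. The uncertainties may be coupled across bins in any convex way.

\begin{theorem}\label{thm:poisson}
There is $C_0$, depending only on $\alpha$ and $\beta$, with the following property. Let $K\subset\prod_i[b_i,2b_i]$ be compact and convex, where $\min_ib_i\ge C_0\log(ed)$. Let $\Dt$ and $\Bg$ be computed in the model $X\sim\Normal(v,\diag(b))$. Then, for every norm,
\[
\frac{c}{C_2}\bigg(\Dt+\frac{\Bg}{\log^{9/2}(ed)}\bigg)-\diam(K)\le\epsilon^*_{\Poi}(K)\le C(\Dt+\Bg).
\]
\end{theorem}

The proof is in Appendix~\ref{app:poisson}. Total variation corresponds to the $\ell_1$ norm. In that case Lemma~\ref{lem:Gamma} and H\"older's inequality give $\Dt\asymp(\sum_ib_i^{2/3})^{3/4}$, the functional found by \citet{valiant} for a simple null. Theorem~\ref{thm:poisson} identifies what systematic uncertainty adds to it: the least favorable sum, over bins, of the error bars of the fitted background.

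\section{Discussion}

For norms of cotype 2, the signals that a convex null can mask beyond its own diameter are determined by posterior second moments. A quadratic statistic is then nearly optimal once its center and weights are learned. The suboptimality of the classical $\chi^2$-test found by \citet{kania} comes from keeping these fixed.

Several questions remain. We have not tried to optimize the exponent $9/2$. The learning rule comes from a minimax argument, and we do not give an efficient algorithm for general $K$. When $\diam(K)$ exceeds $\Dt+\Bg$, the theorem gives only an upper bound on $\epsilon^*(K)$. Poisson bins with very few expected events are not covered. Finally, although \eqref{eq:lowerreg} holds for every norm, it need not be sharp without cotype 2. In particular, we do not address the conjecture of \citet{kania} for $p>2$.

\newpage
\appendix
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

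\section{Properties of the detection and background terms}\label{app:basic}

\begin{proof}[Proof of Lemma~\ref{lem:Gamma}]
(a) Define a quadratic form by
\[
x^\top Mx=\min_{y+z=x}\Big\{\frac{y^\top M_1y}{t}+\frac{z^\top M_2z}{1-t}\Big\}.
\]
Taking $z=0$ or $y=0$ gives the two inequalities. Also $M\in\Maj$, because $\norm{y+z}^2\le\norm{y}^2/t+\norm{z}^2/(1-t)$.

(b) The function $\Gamma^2$ is an infimum of monotone linear functions, so it is monotone and concave. The trace bound holds because $\kappa^2I_d\in\Maj$. Part (a) gives $\Gamma(\Sigma+\Sigma')^2\le\Gamma(\Sigma)^2/t+\Gamma(\Sigma')^2/(1-t)$, and optimizing over $t$ gives subadditivity. Continuity follows from $\Sigma\preceq\Sigma'+\norm{\Sigma-\Sigma'}_FI_d$.

(c) For $M\in\Maj$ we have $E\norm{\Sigma^{1/2}Z}^2\le\tr(M\Sigma)$, so $\gamma\le\Gamma$. For the other inequality, let
\[
\Phi(\Sigma)=\sup\Big\{\sum_i\norm{x_i}^2:\ \sum_ix_ix_i^\top=\Sigma\Big\}\le C_2^2\gamma(\Sigma)^2 .
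\]
This function is superadditive and positively homogeneous, hence concave. At $\Sigma\succ0$ it has a supergradient $M$. By homogeneity, $\Phi(S)\le\tr(MS)$ for all $S\succeq0$, with equality at $\Sigma$. Taking $S=xx^\top$ shows that $M\in\Maj$, so $\Gamma(\Sigma)^2\le\Phi(\Sigma)$. The singular case follows by continuity.

(d) For $M\succeq0$, $\norm{M}_F$ is the maximum of $\tr(MS)$ over the compact convex set $\{S\succeq0:\norm{S}_F\le1\}$. Sion's minimax theorem gives the equality. Taking $S=xx^\top$ with $|x|=1$ gives the inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
(a) We have $\Gamma(\Cov\pi)^2=\inf_{m\in\R^d,\,M\in\Maj}\int(x-m)^\top M(x-m)\,d\pi(x)$, which is concave in $\pi$. The posterior given $W$ is a conditional average of the posterior given $W'$, so Jensen's inequality applies.

(b) The first inequality follows from (a). For the second, fix $x_0\in K$. If $v\in K$, then $v'=x_0+(v-x_0)/t\in K$. Observing $v'+\sigma Z$ is equivalent to observing $v+t\sigma Z$, and the posterior covariance of $v'$ is $t^{-2}$ times that of $v$.

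(c) Let finitely supported priors converge weakly to $\pi$. The marginal densities of $X$ converge pointwise, hence in $L_1$. The posterior covariances converge pointwise and are uniformly bounded. Since $\Gamma$ is continuous, the expectations in \eqref{eq:DB} converge.
\end{proof}

\section{Upper bound on the critical separation}\label{app:upper}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
\textbf{Choice of the rule.} Let $R^2=5(\Bg^2+\Dt^2)$ and $Q=(v-\hat v)^\top\hat M(v-\hat v)$. We claim that some rule satisfies
\begin{equation}\label{eq:rule}
\sup_{v\in K}E_v[Q+U]\le R^2 .
\end{equation}
First fix a prior $\pi$ on $K$. Let $\hat v=E[v\mid X']\in K$. Let $\hat M$ minimize $\tr(M\Cov(v\mid X'))+2\sigma^2\norm{M}_F$ over the first $k$ terms of a dense sequence in $\Maj$. As $k\to\infty$, the $\pi$-average of $E_v[Q+U]$ decreases to
\[
E\inf_{M\in\Maj}\big\{\tr(M\Cov(v\mid X'))+2\sigma^2\norm{M}_F\big\}\le2\Bg(K,\sqrt2\sigma)^2+4\Dt^2\le4(\Bg^2+\Dt^2).
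\]
Here we used Lemma~\ref{lem:Gamma}(a) with $t=1/2$, and Lemma~\ref{lem:B}(b). Since $\Dt>0$, every prior admits a rule with bounded $\hat M$ whose average risk is less than $R^2$.

The risk functions $v\mapsto E_v[Q+U]$ of randomized rules with bounded $\hat M$ form a convex subset of $C(K)$. Suppose it missed the open convex set $\{f:\max f<R^2\}$. The Hahn--Banach theorem would give a probability measure on $K$ under which every such rule has average risk at least $R^2$. This contradiction proves \eqref{eq:rule}.

\textbf{Validity.} Given $(\hat v,\hat M)$, the statistic $T$ has mean $Q$ and variance
\[
8\sigma^4\norm{\hat M}_F^2+8\sigma^2|\hat M(v-\hat v)|^2\le2U^2+4UQ\le2(U+Q)^2 .
\]
For $v\in K$, it follows that $E_v[|T|+U]\le(1+\sqrt2)E_v[Q+U]\le3R^2$. By Markov's inequality, the test with $t=3R^2/\alpha$ is valid.

\textbf{Power.} The assumption on $\epsilon$ gives $\epsilon^2\ge20t/\beta$. Under the alternative, $Q\ge\norm{v-\hat v}^2\ge\epsilon^2$. If $U>t$, the test rejects. Otherwise, Chebyshev's inequality bounds the conditional probability of $T\le t$ by $(2t^2+4tQ)/(Q-t)^2\le20t/Q\le\beta$.
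\end{proof}

\section{Gaussian imitation}\label{app:imitate}

We prove Theorem~\ref{thm:imitate} after two lemmas. The first constructs the weights.

\begin{lemma}\label{lem:weights}
For $n\ge2$, there are smooth functions $t_1,\dots,t_n:[0,1/200]\to(0,2/n]$ with $t_j(0)=j^2/n^3$ and $\sum_jt_j(u)\le1$, such that $\int\sum_j|t_j'(u)|\,du\le2/n$ and
\begin{equation}\label{eq:weights}
\sum_jt_j'(u)\,t_j(u)^k=\begin{cases}-n^{-6},&k=1,\\0,&2\le k\le n.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
On the box $\{x\in\R^n:|x_j-j^2|\le1/2\text{ for all }j\}$, define $l_j(x)=\prod_{i\ne j}x_i/(x_i-x_j)$. Lagrange interpolation at zero shows that $\sum_jl_j(x)x_j^{k-1}$ equals $1$ for $k=1$, and $0$ for $2\le k\le n$. At the center of the box,
\[
|l_j|=\frac{2(n!)^2}{(n-j)!\,(n+j)!}\le2 .
\]
If $|i-j|=r\ge1$, then $|i^2-j^2|\ge r(r+2)\ge3$. Hence $\sum_{i\ne j}|i^2-j^2|^{-1}\le3/2$. Using $(1-y)^{-1}\le e^{3y/2}$ for $0\le y\le1/3$, we get on the whole box
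\[
|l_j(x)|\le2\prod_{i\ne j}\frac{1+1/(2i^2)}{1-1/|i^2-j^2|}\le2e^{\pi^2/12+9/4}\le44 .
\]
Solve $x_j'=-l_j(x)/x_j$ with $x_j(0)=j^2$. Inside the box $|x_j'|\le88$, so the solution stays there for $u\le1/200$. Put $t_j=x_j/n^3$. Then \eqref{eq:weights} holds, and $\int\sum_j|t_j'|\le n^{-2}$. The other bounds follow from $x_j\le j^2+1/2$ and $\sum_j(j^2+1/2)\le n^3$.
\end{proof}

\begin{lemma}\label{lem:expansion}
Let $\zeta$ be a centered random vector in $\R^d$ with all moments finite and Poincar\'e constant at most $\rho$. For $n\ge1$, there are linear functionals $\Lambda_1,\dots,\Lambda_n$, with $\Lambda_1(A)=\tr(A\Cov\zeta)$, such that every smooth $F:\R^d\to\R^d$ with bounded derivatives satisfies
\[
\Big|E\inner{\zeta}{F(\zeta)}-\sum_{k=1}^n\Lambda_k\big(E\nabla^kF(\zeta)\big)\Big|\le\sqrt d\,\rho^{(n+2)/2}\sup|\nabla^{n+1}F| .
\]
\end{lemma}

\begin{proof}
Consider polynomial maps $P:\R^d\to\R^d$ of degree at most $n$. The map $P\mapsto(E\nabla^kP(\zeta))_{k=0}^n$ is triangular with respect to degree. It is therefore a linear bijection onto the tuples of $\R^d$-valued symmetric tensors. Hence $E\inner{\zeta}{P(\zeta)}=\sum_{k=0}^n\Lambda_k(E\nabla^kP(\zeta))$ for some linear functionals $\Lambda_k$. Taking $P$ constant gives $\Lambda_0=0$, and taking $P(x)=Ax$ identifies $\Lambda_1$.

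Given $F$, choose $P$ with $E\nabla^k(F-P)(\zeta)=0$ for $0\le k\le n$. Applying the Poincar\'e inequality entrywise $n+1$ times gives
\[
E|(F-P)(\zeta)|^2\le\rho^{n+1}E|\nabla^{n+1}F(\zeta)|^2 .
\]
It also gives $E|\zeta|^2\le\rho d$. Now apply the Cauchy--Schwarz inequality to $E\inner{\zeta}{(F-P)(\zeta)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:imitate}]
\textbf{Construction.} By scaling, assume $\sigma=1$. Note that $\rho\ge1$, so $n\ge64$. Let $\nu$ have mean $m$ and covariance $\Sigma$, and let $\xi_1,\dots,\xi_n$ be independent draws from it. With the weights of Lemma~\ref{lem:weights}, define
\[
v(u)=m+\sum_jt_j(u)(\xi_j-m),\qquad \theta(u)=2u/n^6 .
\]
The vector $v(u)$ is a convex combination of points of $K$. We take $v_0=v(0)$ and $v_1=v(1/200)$, and note that $\theta(1/200)=(10n^3)^{-2}$.

Put $\zeta_j=\xi_j-m+Z_j$. These vectors are centered, with covariance $\Sigma+I_d$ and Poincar\'e constant at most $\rho$. Let
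\[
W_u=m+\sum_jt_j(u)\zeta_j+\sqrt{\theta(u)}\,(G+Z_0).
\]
By \eqref{eq:weights}, $\sum_jt_j(u)^2+\theta(u)$ is constant in $u$. Its value at $u=0$ is at most $1/n$, so we may write it as $1-s^2$ with $s^2\ge1/2$. Collecting the standard Gaussian terms shows that
\begin{equation}\label{eq:law}
W_u+sZ\quad\text{has the same law as}\quad v(u)+\sqrt{\theta(u)}\,G+Z .
\end{equation}

\textbf{Interpolation.} Fix a measurable $\psi:\R^d\to[0,1]$, and let $f(x)=E\psi(x+sZ)$. The Hermite expansion of $z\mapsto\psi(x+sz)$ gives $\sum_ks^{2k}|\nabla^kf(x)|^2/k!=E\psi(x+sZ)^2\le1$. Thus all derivatives of $f$ are bounded, and
\begin{equation}\label{eq:bessel}
\sup|\nabla^{n+2}f|\le\big(2(n+2)\big)^{(n+2)/2}\le(4n)^{(n+2)/2}.
\end{equation}
By the chain rule and the heat equation,
\begin{equation}\label{eq:derivative}
\frac{d}{du}Ef(W_u)=\sum_jt_j'\,E\inner{\zeta_j}{\nabla f(W_u)}+n^{-6}\tr\big((\Sigma+I_d)E\nabla^2f(W_u)\big).
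\end{equation}
The vector $W_u-t_j\zeta_j$ is independent of $\zeta_j$. Apply Lemma~\ref{lem:expansion} to $F_j(z)=E\nabla f(t_jz+W_u-t_j\zeta_j)$, for which $E\nabla^kF_j(\zeta_j)=t_j^kE\nabla^{k+1}f(W_u)$. Using \eqref{eq:bessel}, we obtain
\[
E\inner{\zeta_j}{\nabla f(W_u)}=\sum_{k=1}^nt_j^k\,\Lambda_k\big(E\nabla^{k+1}f(W_u)\big)+R_j,\qquad
|R_j|\le\sqrt d\,(4n\rho)^{(n+2)/2}(2/n)^{n+1}.
\]
The coefficient of $t_j^k$ does not depend on $j$. Substitute this into \eqref{eq:derivative} and use \eqref{eq:weights}. The terms with $2\le k\le n$ vanish, and the term with $k=1$ cancels the trace. Only $\sum_jt_j'R_j$ remains. Integrating over $u$,
\[
|Ef(W_{1/200})-Ef(W_0)|\le\sqrt d\,(4n\rho)^{(n+2)/2}(2/n)^{n+2}=\sqrt d\,(16\rho/n)^{(n+2)/2}\le\sqrt d\,2^{-n}.
\]
Since $\psi$ was arbitrary, the theorem follows from \eqref{eq:law}.
\end{proof}

\section{Regularization of a prior}\label{app:regular}

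In this section we prove Theorem~\ref{thm:regular}. Rescaling $K$ and $\sigma$ together, we assume that $\sigma=\sqrt2$. All priors are finitely supported. For $v\sim\nu$, a \emph{label} is a finitely valued random variable $\omega$ jointly distributed with $v$, and $\nu_\omega$ is the posterior of $v$ given $\omega$. Define
\[
J(\omega)=\int_1^2I(\omega;v+\sqrt\tau Z)\,d\tau\ \le\ I(\omega;v),
\]
where $Z$ is independent of $(\omega,v)$. Thus $J(\omega)$ measures what a fresh observation reveals about the label.

\subsection{A criterion for regularity}

\begin{lemma}\label{lem:criterion}
If $2J(\omega)\le I(\omega;v)$ for every label $\omega$, then $\nu$ is $2$-regular.
\end{lemma}

\begin{proof}
Let $Y=v+\sqrt2Z$. By data processing, $I(\omega;Y)\le J(\omega)\le I(\omega;v)/2$. Given $h$ with $Eh(v)=0$, apply this to the label with $\Pr(\omega=\pm1\mid v)=(1\pm\eta h(v))/2$. Expanding to second order as $\eta\to0$ gives
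\[
E\big[E(h(v)\mid Y)^2\big]\le\tfrac12Eh(v)^2 .
\]
Now let $Ef(Y)=0$, and take $h(v)=E[f(Y)\mid v]$. Then $Eh(v)^2=E[f(Y)E(h(v)\mid Y)]$, so the Cauchy--Schwarz inequality gives $Eh(v)^2\le\frac12\Var f(Y)$. By the law of total variance and the Gaussian Poincar\'e inequality,
\[
\Var f(Y)\le2E\Var(f(Y)\mid v)\le2\sigma^2E|\nabla f(Y)|^2.\qedhere
\]
\end{proof}

\subsection{Resampling a label}

The key step is that any label can be replaced by one that is computed from data, with little loss in $J$.

\begin{lemma}\label{lem:resample}
Let $0<a\le1/2$. For every label $\omega$, there is a label $\omega'$ that is a garbling of $v+aZ$ and satisfies
\[
I(\omega';v)\le I(\omega;v)\qquad\text{and}\qquad J(\omega')\ge J(\omega)-5a\,I(\omega;v).
\]
\end{lemma}

\begin{proof}
Write $H=I(\omega;v)$. If $H=0$, take $\omega'$ constant. Otherwise, replace $\omega$ by an independent uniform label with a small probability. This does not increase $H$, and changes $J(\omega)$ by an arbitrarily small amount. It therefore suffices to prove the lemma with $4$ in place of $5$ when all $\Pr(\omega=w\mid v)$ are positive.

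We use de Bruijn's identity in the following form. If $Z$ is independent of $(\omega,W)$, and $Y=W+\sqrt tZ$, then
\begin{equation}\label{eq:debruijn}
\frac{d}{dt}I(\omega;Y)=-\frac12E|\nabla\log k_\omega(Y)|^2,\qquad\text{where }k_w(y)=\Pr(\omega=w\mid Y=y).
\end{equation}
This is the difference of the usual identities for the entropies of $Y$ and of $Y$ given $\omega$.

\textbf{Construction.} For $s>0$, let $V=v+sZ_1$ and $h_w(x)=\Pr(\omega=w\mid V=x)$. By \eqref{eq:debruijn}, the integral of $E|\nabla\log h_\omega(V)|^2$ over $s^2\in[a^2,2a^2]$ is at most $2H$. Hence we can fix $s\in[a,\sqrt2a]$ with
\begin{equation}\label{eq:fisherV}
s^2E|\nabla\log h_\omega(V)|^2\le4H .
\end{equation}
Draw $\omega'$ with $\Pr(\omega'=w\mid v,Z_1)=h_w(V)$. Since $s\ge a$, it can be realized as a garbling of $v+aZ$. The pair $(\omega',V)$ has the same law as $(\omega,V)$, so
\begin{equation}\label{eq:dpi}
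I\big(\omega';(v,Z_1)\big)=I(\omega';V)=I(\omega;V)\le H .
\end{equation}
In particular, $I(\omega';v)\le H$.

\textbf{Interpolation between reused and fresh noise.} For $0\le r\le s$ and $1\le\tau\le2$, let
\[
Y_{r,\tau}=v+rZ_1+\sqrt{\tau-r^2}\,Z_2,\qquad \mathcal I(r,\tau)=I(\omega';Y_{r,\tau}).
\]
At $r=0$ the noise is independent of $(\omega',v)$, so $\int_1^2\mathcal I(0,\tau)\,d\tau=J(\omega')$. At $r=s$ we have $Y_{s,\tau}=V+\sqrt{\tau-s^2}Z_2$. Hence $(\omega',Y_{s,\tau})$ has the same law as $(\omega,Y_{s,\tau})$, and $\int_1^2\mathcal I(s,\tau)\,d\tau=J(\omega)$.

Let $p$ be the density of $Y_{r,\tau}$, which does not depend on $r$. The joint density of $(\omega',Y_{r,\tau})$ is
\[
q_w(y)=\sum_x\nu(x)\varphi_\tau(y-x)\,Eh_w\Big(x+\frac{sr}{\tau}(y-x)+s\sqrt{1-r^2/\tau}\,Z\Big),
\]
where $\varphi_\tau$ is the density of $\Normal(0,\tau I_d)$. Put $k_w=q_w/p$. The functions $h_w$ are bounded away from zero and have bounded derivatives. Hence $\log k_w$ is bounded, and $|\partial_rq_w|+|\nabla q_w|$ is at most a multiple of $(1+|y|)p(y)$. This justifies the differentiations below. Since $\sum_w\partial_rq_w=0$,
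\[
\partial_r\mathcal I=\sum_w\int(\partial_rq_w)\log k_w .
\]
Given $v$, the vectors $V$ and $Y_{r,\tau}$ are jointly Gaussian. Their marginals do not depend on $r$, and their cross-covariance is $srI_d$. For a fixed function $f$, Gaussian integration by parts therefore gives
\[
\int(\partial_rq_w)f=\partial_rE[h_w(V)f(Y_{r,\tau})]=s\,E\inner{\nabla h_w(V)}{\nabla f(Y_{r,\tau})}.
\]
Taking $f=\log k_w$ and summing over $w$, we get
\[
\partial_r\mathcal I=s\,E\inner{\nabla\log h_{\omega'}(V)}{\nabla\log k_{\omega'}(Y_{r,\tau})}.
\]
By \eqref{eq:debruijn}, $E|\nabla\log k_{\omega'}(Y_{r,\tau})|^2=-2\partial_\tau\mathcal I$. The Cauchy--Schwarz inequality and \eqref{eq:fisherV} now give
\[
|\partial_r\mathcal I|^2\le8H\,(-\partial_\tau\mathcal I).
\]
By \eqref{eq:dpi}, $0\le\mathcal I\le H$, so $\int_1^2(-\partial_\tau\mathcal I)\,d\tau\le H$. Hence $\int_1^2|\partial_r\mathcal I|\,d\tau\le\sqrt8H$ for every $r$. Integrating over $r\in[0,s]$ yields $|J(\omega)-J(\omega')|\le\sqrt8\,sH\le4aH$.
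\end{proof}

\subsection{Iteration}

\begin{lemma}\label{lem:decomposition}
Let $v\sim\nu$, let $L\ge2$ be an integer, and let $a=1/(90L)$. There is a label $\Omega$ that is a garbling of $(v+aZ_1,\dots,v+aZ_{L-1})$, and there are $2$-regular priors $\nu^*_\Omega$ on the support of $\nu$, such that
\[
E\KL(\nu^*_\Omega\,\|\,\nu_\Omega)\le9L\,2^{-L}\tr\Cov\nu .
\]
\end{lemma}

\begin{proof}
\textbf{The potential.} For $0\le k\le L$, put $\lambda_k=3-k/L$. For a prior $\mu$ on the support of $\nu$, and a label $\omega$ of $v\sim\mu$, define
\[
\val_k(\omega)=\lambda_kJ(\omega)-I(\omega;v),\qquad \Psi_k(\mu)=\sup_\omega\val_k(\omega)\ge0 .
\]
By the chain rule, $\val_k(\omega)=F_k(\mu)-EF_k(\mu_\omega)$, where $F_k(\mu)$ is $\lambda_k\int_1^2I(v;v+\sqrt\tau Z)\,d\tau$ minus the entropy of $\mu$. Labels correspond to finite convex decompositions of $\mu$, and $F_k$ is continuous on a compact simplex. By Carath\'eodory's theorem, the supremum is attained. Following any label $\omega$ by an optimal label for $\mu_\omega$ shows that
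\begin{equation}\label{eq:potential}
E\Psi_k(\mu_\omega)\le\Psi_k(\mu)-\val_k(\omega).
\end{equation}
Let $\omega$ be optimal for $\Psi_{k+1}(\mu)$. Since $\val_{k+1}(\omega)\ge0$, we have both $I(\omega;v)\le3J(\omega)$ and $\Psi_k(\mu)\ge\val_k(\omega)\ge J(\omega)/L$. Therefore
\begin{equation}\label{eq:small}
I(\omega;v)\le3L\,\Psi_k(\mu).
\end{equation}

\textbf{One round.} Apply Lemma~\ref{lem:resample} to this optimal $\omega$. The resulting label satisfies $\val_{k+1}(\omega')\ge\Psi_{k+1}(\mu)-15aI(\omega;v)$. By \eqref{eq:potential} and \eqref{eq:small},
\[
E\Psi_{k+1}(\mu_{\omega'})\le45aL\,\Psi_k(\mu)=\tfrac12\Psi_k(\mu).
\]

\textbf{All rounds.} Start from $\nu$, and run this step for $k=0,\dots,L-2$. In round $k$, take $\mu$ to be the posterior given the labels drawn so far, and draw the new label from the new observation $v+aZ_{k+1}$. Let $\Omega$ be the list of these labels. Since $\Psi_0(\nu)\le3I(v;v+Z)\le\frac32\tr\Cov\nu$, we get
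\[
E\Psi_{L-1}(\nu_\Omega)\le3\cdot2^{-L}\tr\Cov\nu .
\]
Finally, for each posterior $\mu=\nu_\Omega$, let $\omega$ be optimal for $\Psi_L(\mu)$. By \eqref{eq:potential}, $\Psi_L(\mu_w)=0$ for every value $w$ of positive probability. Since $\lambda_L=2$, Lemma~\ref{lem:criterion} shows that these $\mu_w$ are $2$-regular. Also $E\KL(\mu_\omega\|\mu)=I(\omega;v)$. By \eqref{eq:small}, one of them satisfies $\KL(\mu_w\|\mu)\le3L\Psi_{L-1}(\mu)$. We take it as $\nu_\Omega^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
\textbf{Stability of the covariance.} Fix $y\in\R^d$, and write $A(\mu)=\int|x-y|^4\,d\mu(x)$. Let $\mu,\mu^*$ be priors on $K$, with $\mu^*$ being $2$-regular, and put $\eta=\KL(\mu^*\|\mu)$. Recall that $\Cov\mu=\frac12\iint(x-x')(x-x')^\top d\mu^{\otimes2}$. Hence $\Cov\mu\preceq\Cov\mu^*+\Delta$, where $\Delta$ is the same expression with $(\mu^{\otimes2}-(\mu^*)^{\otimes2})_+$ in place of $\mu^{\otimes2}$. This measure is at most $\mu^{\otimes2}$, and by Pinsker's inequality its mass is at most $\sqrt\eta$. The Cauchy--Schwarz inequality gives $\tr\Delta\le2\eta^{1/4}A(\mu)^{1/2}$. By Lemma~\ref{lem:Gamma}(b),
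\[
\Gamma(\Cov\mu)^2\le2\Gamma_*^2+4\kappa^2\eta^{1/4}A(\mu)^{1/2}.
\]
Apply this to the pairs $(\nu_\Omega,\nu^*_\Omega)$ of Lemma~\ref{lem:decomposition}. We have $EA(\nu_\Omega)=A(\nu)$ and $\tr\Cov\nu\le A(\nu)^{1/2}$. By Lemma~\ref{lem:B}(a) and H\"older's inequality, every finitely supported prior $v\sim\nu$ on $K$ satisfies
\begin{equation}\label{eq:conditional}
E\,\Gamma\big(\Cov(v\mid v+aZ_1,\dots,v+aZ_{L-1})\big)^2\le2\Gamma_*^2+4\kappa^2(9L2^{-L})^{1/4}A(\nu)^{5/8}.
\end{equation}

\textbf{Localization.} Let $v\sim\pi$, with $\pi$ finitely supported on $K$, and let $Y_0=v+aZ_0$. For each $y$, apply \eqref{eq:conditional} with $\nu$ equal to the posterior given $Y_0=y$, and then average over $Y_0$. The average of $A(\nu)$ is $E|aZ_0|^4=a^4d(d+2)\le d^2$. The $L$ observations together are equivalent to one observation with noise level $a/\sqrt L$. By Jensen's inequality and Lemma~\ref{lem:B}(c),
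\[
\Bg(K,a/\sqrt L)^2\le2\Gamma_*^2+4\kappa^2(9L2^{-L})^{1/4}d^{5/4}.
\]
Choose $L=\lceil C\log(ed)\rceil$ so that the last term is at most $\kappa^2$. By Lemma~\ref{lem:B}(b), $\Bg(K,\sqrt2)\le90\sqrt2\,L^{3/2}(2\Gamma_*^2+\kappa^2)^{1/2}$, as required.
\end{proof}

\section{Explicit bounds on the background term}\label{app:cor}

We take $\sigma=1$ throughout this section.

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
Fix a prior on $K$, and let $\Sigma=E\Cov(v\mid X)$. By concavity, $E\,\Gamma(\Cov(v\mid X))^2\le\Gamma(\Sigma)^2$. The posterior mean $\hat v(x)=E[v\mid X=x]$ lies in $K$, and its Jacobian is $\Cov(v\mid X=x)$. Fix $x_0\in K$, and let $f(z)=E\hat v(v+z)-x_0$. Then $\norm{f(z)}\le\diam(K)$, and the degree-one Hermite component of $f$ is $z\mapsto(E\nabla f(Z))z=\Sigma z$.

Pisier's inequality \citep[Chapter 2]{pisier} states that, for functions with values in a $d$-dimensional normed space, the projection onto this component has norm at most $C\log(ed)$ in Gaussian $L_2$. Hence $\gamma(\Sigma^2)\le C\log(ed)\diam(K)$. For every $t>0$ we have $2\Sigma\preceq t^2\Sigma^2+t^{-2}I_d$. Using Lemma~\ref{lem:Gamma} and optimizing over $t$,
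\[
\Gamma(\Sigma)^2\le2\,\Gamma(\Sigma^2)\Gamma(I_d)\le C\,C_2^2\log(ed)\diam(K)\,w .
\]
The first claim now follows from Proposition~\ref{prop:upper}.

For the second, let $\mu$ be finitely supported on $K$. Then $\Cov\mu\preceq\sum_x\mu(x)xx^\top$, which is the covariance of $\sum_xg_x\sqrt{\mu(x)}\,x$. In the norm whose unit ball is $K$, this vector has root mean square at most $T_2$. Hence $\Gamma(\Cov\mu)\le C_2T_2\diam(K)$, and the same bound holds for $\Bg$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
Put $h=m^{1/4}$ and $r=hg^{1/p-1/2}\lambda^{p/2}$. Taking $M=g^{2/p-1}I_d$ and $S=I_d/\sqrt d$ in Lemma~\ref{lem:Gamma}(d) shows that $\Dt\asymp hg^{1/p-1/4}$. This settles $\epsilon_0=0$, so let $\epsilon_0>0$. We must show that $\epsilon_1^*(\epsilon_0)$ is of order $\Dt+r$ up to logarithms. Note that $\epsilon_0/r=(\lambda/g^{1/p})^{1-p/2}\le1$.

\textbf{Upper bound.} For any positive $s_1,\dots,s_g$, H\"older's inequality shows that
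\[
x^\top\hat Mx=\Big(\sum_js_j^p\Big)^{2/p-1}\sum_js_j^{p-2}|x_j|^2
\]
defines a member of $\Maj$. If the $s_j$ are functions of $X$, then $\Bg^2\le\sup_{v\in K}E_v[v^\top\hat Mv]$. Let $\hat r_j^2=(|X_j|^2-m)_+$ and $\bar h=Ch\sqrt{\log(eg)}$. By Gaussian and $\chi^2$ tail bounds, with probability at least $1-g^{-2}$,
\begin{equation}\label{eq:event}
\big|\hat r_j^2-|v_j|^2\big|\le\tfrac12|v_j|^2+\bar h^2\quad\text{for all }j.
\end{equation}
Call block $j$ large if $\hat r_j^2>2\bar h^2$. Put $s=r/g^{1/p}$. Let $s_j=s+\min(\hat r_j,\epsilon_0)$ for large blocks, and $s_j=s$ otherwise. Under \eqref{eq:event}, large blocks have $\min(\hat r_j,\epsilon_0)\asymp|v_j|$, and the others have $|v_j|^2\le6\bar h^2$. Since $s^{p-2}h^{2-p}\epsilon_0^p=r^p$, we get
\[
\sum_js_j^p\lesssim r^p,\qquad\sum_js_j^{p-2}|v_j|^2\lesssim\epsilon_0^p+s^{p-2}\bar h^{2-p}\epsilon_0^p\lesssim r^p\sqrt{\log(eg)}.
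\]
If \eqref{eq:event} fails, the bounds $s\le s_j\le2r$ still give $v^\top\hat Mv\le2g^2r^2$. Hence $\Bg^2\lesssim r^2\sqrt{\log(eg)}$, and Proposition~\ref{prop:upper} applies.

\textbf{Lower bound.} By \eqref{eq:lowerD}, $\epsilon_1^*(\epsilon_0)\gtrsim\Dt$, which suffices if $\lambda<1$. Otherwise, let $k=\lfloor\lambda^p\rfloor$, and form $k$ disjoint groups of $\lfloor g/k\rfloor$ blocks. Independently in each group, choose one block uniformly and fill it with independent signs times $a=m^{-1/4}$. Set all other entries to zero. This prior $\nu$ is supported on $K$. Its covariance is $a^2/\lfloor g/k\rfloor$ times the identity on at least $g/2$ blocks, so $\gamma(\Cov\nu)\gtrsim r$.

It remains to check regularity. If measures $\mu_i$ have Poincar\'e constant at most $\rho$, and $\chi^2(\mu_i\|\mu_j)\le\chi$ for all $i,j$, then any mixture of them has constant at most $(1+\chi/2)\rho$. This follows from the law of total variance and $(E_{\mu_i}f-E_{\mu_j}f)^2\le\chi\Var_{\mu_j}f$; see \citet{chen}. In particular, $P_1=\frac12\Normal(a,1)+\frac12\Normal(-a,1)$ has a bounded Poincar\'e constant. Let $P_0=\Normal(0,1)$. Then $\chi^2(P_1\|P_0)=\cosh(a^2)-1\le a^4$, and $\chi^2(P_0\|P_1)\le2a^4$ because $dP_1/dP_0\ge e^{-1/2}$. Within one group, the laws of $X$ given the chosen block are products of $P_0$ and $P_1$. Their pairwise $\chi^2$-divergences are at most $e^{3ma^4}=e^3$. By the mixture bound and tensorization, $\nu$ is $C$-regular. Now \eqref{eq:lowerreg} gives $\epsilon^*(K)\ge cr/\log^3(ed)-2\epsilon_0$. Together with \eqref{eq:lowerD}, this proves both claims.
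\end{proof}

\section{Critical separation for the Poisson sequence model}\label{app:poisson}

\begin{lemma}\label{lem:kernels}
For each $b\ge1$, there are Markov kernels that perform the following conversions with total variation error at most $Ce^{-cb}$:
\begin{enumerate}
\item[(a)] from $\Poi(v)$ to $\Normal(v,400b)$, simultaneously for all $0\le v\le4b$;
\item[(b)] from $\Normal(v,b/100)$ to $\Poi(v)$, simultaneously for all $v\ge b/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we give a signed kernel $k$ of total mass one that performs the conversion exactly. Its normalized positive part is a Markov kernel, whose error is at most the expected mass of the negative part of $k$. Let $H_n$ be the Hermite polynomials, defined by $\sum_nH_n(x)t^n/n!=e^{xt-t^2/2}$. Recall that $H_n(x)\ge0$ for $x\ge2\sqrt n$.

(a) Let $A=20\sqrt b$, and let $\varphi$ be the standard normal density. On input $n$, use
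\[
k_n(y)=\varphi(y)A^{-n}H_n(y+A)=\varphi(y)\sum_{j=0}^n\binom njA^{-j}H_j(y).
\]
It has mass one. By the generating function, its average over $n\sim\Poi(v)$ is $\varphi(y-v/A)$, so the output $Ay$ has the required law. By orthogonality,
\[
\int k_n^2/\varphi=\sum_j\binom nj^2j!\,A^{-2j}\le(1+n/A^2)^n .
\]
If $n\le A^2/16=25b$, then $k_n(y)\ge0$ for $y\ge-A/2$. By the Cauchy--Schwarz inequality, the negative mass is at most $e^{-A^2/16+A^2/512}$. An input $n>25b$ has probability at most $(4eb/n)^n$. It therefore contributes at most $(4eb/n)^n(1+n/A^2)^{n/2}\le2^{-n}$ to the expected negative mass.

(b) Let $u=b/100$. On input $x$, use
\[
k_x(j)=e^{-x-u/2}\frac{u^{j/2}}{j!}H_j\Big(\frac{x+u}{\sqrt u}\Big),\qquad\text{so that}\qquad\sum_{j\ge0}k_x(j)z^j=e^{(z-1)x-u(z-1)^2/2}.
\]
It has mass one. The average of this generating function over $x\sim\Normal(v,u)$ is $e^{(z-1)v}$, as required. Cauchy's estimate on $|z|=2$ gives $|k_x(j)|\le2^{-j}e^{3|x|+5u}$. If $x\ge25u$, then $k_x(j)\ge0$ for $j\le6x$. The negative mass is then at most $2^{1-6x}e^{3.2x}\le2e^{-0.9x}$. If $x<25u$, put $y=v-x$. Since $v\ge50u$, we have $y\ge\max(|x|,25u)$. Hence $\sum_j|k_x(j)|\le2e^{3.2y}\le2e^{y^2/(4u)}$. Integrating this against the $\Normal(0,u)$ density over $y\ge25u$ gives at most $Ce^{-cu}$.
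\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Let $\eta=C\sum_ie^{-cb_i}$, which is as small as we wish when $C_0$ is large. We apply Lemma~\ref{lem:kernels} to each coordinate.

Take a test for the model $\Normal(v,400\diag(b))$. Given Poisson counts, reject if some $N_i>3b_i$, or if this test rejects the converted data. The first event has probability at most $\eta$ under the null, and at least $1-\eta$ if some $v_i>4b_i$. If all $v_i\le4b_i$, the conversion has error at most $\eta$. We obtain a Poisson test with the same separation, whose error probabilities are larger by at most $2\eta$.

Conversely, take a Poisson test. Given $X\sim\Normal(v,\diag(b)/100)$, reject if some $X_i<3b_i/4$, or if the Poisson test rejects the converted data. The first event has probability at most $\eta$ under the null, and at least $1-\eta$ if some $v_i<b_i/2$. Otherwise the conversion has error at most $\eta$. Again the error probabilities increase by at most $2\eta$.

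Choose $C_0$ so that $4\eta\le\min(\alpha,\beta,\delta)$. Then $\epsilon^*_{\Poi}(K)$ lies between the critical separations of the two Gaussian models, at error levels that depend only on $\alpha$ and $\beta$. Apply Theorem~\ref{thm:main} to each. By \eqref{eq:DB} and Lemma~\ref{lem:B}(b), changing the noise level by a constant factor changes $\Dt$ and $\Bg$ by at most a constant factor.
\end{proof}

\end{document}
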